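\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Discussion}[Theorem]{Discussion}
\numberwithin{equation}{section}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\Z}{\mathbb Z}
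\newcommand{\Ab}{\overline A}
\newcommand{\ux}{\underline x}
\newcommand{\pfd}{\mathrm{perfd}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Almost zero elements via Fontaine rings]
{Vanishing of almost zero elements over absolute integral closures via Fontaine rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete local domain of mixed characteristic with $F$-finite residue field. We prove that the quotient of $R^+$ by a system of parameters has no nonzero almost zero element, and that it embeds in the corresponding quotient of every perfectoid big Cohen-Macaulay $R^+$-algebra. This is the mixed characteristic analogue of Smith's theorem on the plus closure of parameter ideals. The main step is a finiteness theorem for Frobenius orbits in the local cohomology of the Fontaine ring of $R^+$. Applications to splinters and test ideals are given.
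\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\fm)$ be a complete Noetherian local domain of mixed characteristic $p>0$ and dimension $d$. Let $R^+$ be its absolute integral closure, with $p$-adic completion $\widehat{R^+}$. An $R$-algebra $B$ is \textit{big Cohen-Macaulay} if some system of parameters is a regular sequence on $B$; this includes the condition $\fm B\ne B$. Fix a real valuation $v$ on $R^+$ that is non-negative on $R$ and positive on $\fm$.

\begin{Definition}
An element $\eta$ of an $R^+$-module is \textit{almost zero} if for every $\epsilon>0$ there is $b\in R^+$ with $v(b)<\epsilon$ and $b\eta=0$. It is \textit{$p$-almost zero} if $p^{\epsilon}\eta=0$ for all rational $\epsilon>0$.
\end{Definition}

Following ideas of Roberts~\cite{Ro}, Shimomoto~\cite{Sh} used Fontaine rings to construct an $R^+$-algebra $B$ with $\fm B\neq B$ on which one system of parameters is regular up to $p$-almost zero elements. His construction left open whether $1\in B/\fm B$ is almost zero. Andr\'e~\cite{An1},~\cite{An2} later proved that big Cohen-Macaulay algebras exist and can be chosen perfectoid, and Bhatt~\cite{Bh} proved that $\widehat{R^+}$ is one. Thus the modules $H^i_\fm(R^+)$ vanish for $i<d$.

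There remains the question whether $H^d_\fm(R^+)$, or equivalently the quotient of $R^+$ by a system of parameters, contains any nonzero almost zero element. In characteristic $p$ it does not, by Smith's theorem that tight closure equals plus closure for parameter ideals~\cite{Sm}, combined with~\cite{HH}. In mixed characteristic the known comparisons involve a perturbation. Cai, Lee, Ma, Schwede and Tucker~\cite{CLM} identify the closure given by large perfectoid big Cohen-Macaulay algebras with Heitmann's extended plus closure~\cite{He}, which allows multipliers $b^{1/n}$. For rings of finite type over a discrete valuation ring, Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek~\cite{BMP} show that the test ideal perturbed by $p^\epsilon$ is computed by one alteration, and they ask whether this holds without the perturbation. Our main theorem removes the perturbation.

A field $k$ of characteristic $p$ is \textit{$F$-finite} if $[k:k^p]<\infty$. If $R/\fm$ is $F$-finite, put $R'=R$. Otherwise, as in~\cite{Sh}, let $R'$ be obtained from $R$ by making the residue field perfect (see Theorem~\ref{final}).

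\begin{MainTheorem}
Let $(R,\fm)$ be a complete local domain of mixed characteristic, and let $B=\widehat{R'^{+}}$. For every system of parameters $\ux$ of $R$:
\begin{enumerate}
\item $\ux$ is a regular sequence on $B$;
\item the only almost zero element of $B/\ux B$ is $0$;
\item the map $B/\ux B\to B'/\ux B'$ is injective for every perfectoid $B$-algebra $B'$ that is big Cohen-Macaulay over $R$.
\end{enumerate}
\end{MainTheorem}

Statement (1) is Bhatt's theorem, which we use; (2) and (3) are the new assertions. In Section 6 we deduce, for $F$-finite residue fields, that $\mathbb Q$-Gorenstein splinters are perfectoid BCM-regular and that the question of~\cite{BMP} has a positive answer for rings of finite type over a complete discrete valuation ring.

The outline of the proof is that of~\cite{Sm} and~\cite{HL}: induction on primes produces a module of finite length, and a Frobenius-stable module of finite length must vanish. Section 3 supplies the induction. As in~\cite{Bh}, the Frobenius map comes from the Fontaine ring of $R^+$ and is controlled on alterations. The difficulty is that the Fontaine ring is not integral over its natural Noetherian subring, so a Frobenius orbit has no evident finiteness. Section 4 bounds the orbits of $p$-almost zero classes by a computation with Witt vectors.

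\section{Preliminaries}

We write $M/a$ for $M/aM$. Perfectoid rings are meant in the sense of~\cite{BMS}, and $(-)_\pfd$ denotes perfectoidization~\cite{BS}. The $\fm$-adic completion of a big Cohen-Macaulay algebra is \textit{balanced}, that is, every system of parameters is regular on it (\cite{BH}, 8.5.1 and 8.5.3). It is perfectoid if the algebra is (\cite{CS}, 2.1.11). Over a regular local ring, a balanced big Cohen-Macaulay algebra is faithfully flat.

\begin{Theorem}[Bhatt; \cite{Bh}, Theorems 1.1 and 1.11, Corollary 5.17]\label{Bhatt}
\mbox{}
\begin{enumerate}
\item $\widehat{R^+}$ is a balanced big Cohen-Macaulay $R$-algebra.
\item If $S$ is an excellent domain of characteristic zero and $X\to\Spec S$ is an alteration with absolute integral closure $X^+$, then $R\Gamma(X^+,\cO/p)=S^+/p$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Ma, Schwede; \cite{MS}, Theorem 4.9]\label{dominate}
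Any set of perfectoid balanced big Cohen-Macaulay $R^+$-algebras maps, over $R^+$, to a single such algebra.
\end{Theorem}

\begin{Theorem}[Bhatt, Scholze; \cite{BS}, Section 10.1, Theorem 10.9, and the proof of Theorem 7.14]\label{purity}
Let $C$ be a perfectoid ring, let $g\in C$, and let $\fg$ be the kernel of $C\to(C/g)_\pfd$.
\begin{enumerate}
\item Modulo $p$, the ideal $\fg$ is idempotent, and it generates $(g^{1/p^\infty})$ in any perfectoid $C$-algebra containing compatible $p$-power roots of $g$.
\item Let $C'$ be a finite, finitely presented $C$-algebra with an action of a finite group $G$, which is a $G$-Galois cover after inverting $g$. Then $C''=C'_\pfd$ is a perfectoid ring, and $\fg$ kills the cokernels of $C\to (C'')^G$ and of $(C''\otimes_CC'')/p\to\prod_GC''/p$.
\item \textup{(Andr\'e's flatness lemma.)} The map $C\to(C[Z^{1/p^\infty}]/(Z-g))_\pfd$ is faithfully flat modulo $p$.
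\end{enumerate}
\end{Theorem}

The \textit{Fontaine ring} of a ring $D$ is $\bE(D)=\varprojlim D/p$, the limit along the Frobenius map $\bF$.

\begin{Theorem}[\v Cesnavi\v cius, Scholze; \cite{CS}, Theorem 2.2.7]\label{tilt}
Let $D$ be a $p$-henselian, $p$-torsion-free ring with perfectoid $p$-adic completion. Let $Z$ be a closed subset of $\Spec D/p$, viewed also in $\Spec\bE(D)$. Then the \'etale cohomology groups $H^i_Z(D,\mathbb F_p)$ and $H^i_Z(\bE(D),\mathbb F_p)$ are isomorphic.
\end{Theorem}

We need proper regular alterations of complete local domains. They come from the induction by which Gabber proves local uniformization (\cite{ILO}, Expos\'e VII). We abbreviate ``simple normal crossings'' to snc.

\begin{Lemma}\label{alteration}
Let $S$ be a complete local domain of mixed characteristic and $0\ne g\in S$. There is a projective alteration $X\to\Spec S$ such that $X$ is regular and the support of $\operatorname{div}_X(g)$ is an snc divisor.
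\end{Lemma}

\begin{proof}
Call an excellent integral scheme \textit{resolvable} if, for every alteration $Y$ of it and every nowhere dense closed $Z\subset Y$, some regular projective alteration of $Y$ turns $Z$ into an snc divisor. An integral scheme that is dominant and of finite type over a resolvable scheme is resolvable (\cite{Te}, Theorem 4.3.1, for the set of all primes).

If the lemma holds in a given dimension, then $\Spec S$ is resolvable in that dimension. Indeed, we may assume that $Y$ is integral and projective and that $Z$ is a Cartier divisor. Then $Y$ is the blowup of an ideal $(h_1,\ldots,h_m)$, with $h_i\ne0$, of the complete local domain $\Gamma(Y,\cO)$. Apply the lemma to this ring and a nonzero multiple of $h_1\cdots h_m$ vanishing on the image of $Z$. The $h_i$ become locally units times monomials. Repeatedly blowing up intersections of two components of the snc divisor makes their ideal invertible, and the resulting scheme dominates $Y$.

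Now use induction on $\dim S$; in dimension one, normalize. Suppose $\dim S\ge2$. By Gabber's partial algebraization (\cite{ILO}, Expos\'e V, Th\'eor\`eme 3.1.3), we may replace $S$ by a finite normal extension so that the following holds. The ring $S$ is a completed local ring of an integral scheme $Y$, dominant and of finite type over a complete local domain of smaller dimension, and $V(g)$ is the preimage of a nowhere dense closed subset $Z\subset Y$. By induction $Y$ is resolvable. Resolve $(Y,Z)$, pull back along the regular morphism $\Spec S\to Y$, and take a connected component.
\end{proof}

The next lemma is a standard descent argument (compare \cite{Sm}, Section 5).

\begin{Lemma}\label{descent}
Let $S\to S'$ be a regular local homomorphism of Noetherian local domains. Then $IS'^+\cap S=IS^+\cap S$ for every ideal $I\subseteq S$.
\end{Lemma}

\begin{proof}
Let $z\in IS'^+\cap S$. By Popescu's theorem, there are a smooth $S$-algebra $T$ with nonempty closed fiber and a finite $T$-algebra $T'$ such that $\Spec T'\to\Spec T$ is onto and $z\in IT'$. For each maximal ideal $\mathfrak P$ of $S^+$, the ring $S^+_{\mathfrak P}$ is strictly henselian, so it receives an $S$-algebra map from $T$. This map extends to $T'$ because $S^+_{\mathfrak P}$ is absolutely integrally closed. Hence $z\in IS^+_{\mathfrak P}$ for all $\mathfrak P$. The other inclusion is clear.
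\end{proof}

\subsection*{Notation}
Let $A=V[[y_2,\ldots,y_d]]$, where $V$ is a Cohen ring with $F$-finite residue field $k$, and put $\Ab=A/p$. Let $T_1,\ldots,T_r$ be the units $1+y_i$ together with lifts of a $p$-basis of $k$. They form a $p$-basis of $\Ab$, so $\Z[T]\to A$ is formally \'etale modulo every power of $p$.

Choose in $A^+$ compatible $p$-power roots of the $T_i$ and compatible primitive $p^n$-th roots of unity $\zeta_n$. Put $\zeta=\zeta_3$ and $\pi=\zeta-1$, so that $A[\zeta]/\pi=\Ab$. For $n\geq3$, the ring $A_n=A[\zeta_n,T^{1/p^n}]$ is regular, with $A_n/(\zeta_n-1)=\Ab^{1/p^n}$. Let $A_\infty$ and $\fo$ be the $p$-adic completions of $\bigcup A_n$ and $\bigcup\Z_p[\zeta_n]$. Both are perfectoid, and $A_\infty/\pi$ is free over $\Ab$. By Theorem~\ref{Bhatt}, $A^+/\pi$ is faithfully flat over $\Ab$ and over each $A_n/\pi$.

For a prime $\fp\subset\Ab$ of height $c$ and a complex $K$, write
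$$
H_\fp(K)=H^c_\fp(K_\fp).
$$
Then $I_\fp=H_\fp(\Ab)$ is the injective hull of $\Ab/\fp$ and has flat dimension $c$. For complexes of $\Ab$-modules we have $H_\fp(K)=H^0(I_\fp\otimes^LK)$. Unadorned tensor products are over $\Ab$. Finally, let
$$
N_\fp\subseteq I_\fp\otimes A^+/\pi
$$
be the submodule of $p$-almost zero elements. Our aim is to prove $N_\fp=0$.

\section{Traces and a criterion for almost vanishing}

In this section we describe $N_\fp$ by linear equations that do not depend on $\fp$. The use of almost purity to supply test elements follows~\cite{CLM}, Section 5. Proposition~\ref{criterion} is a counterpart, for complete rings, of \cite{BMP}, Theorem C.

Let $S\subset A^+$ be the integral closure of $A[\zeta]$ in a finite Galois extension of its fraction field, with group $G$. Choose $0\ne g\in pA$ such that $S[1/g]$ is \'etale over $A[\zeta][1/g]$. Put
$$
S_\infty=(S\otimes_{A[\zeta]}A_\infty)_\pfd,
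$$
and let $\fg\subset A_\infty$ be as in Theorem~\ref{purity}. The natural map $S_\infty\to\widehat{A^+}$ shows that $A_\infty\to S_\infty$ is injective. The operator $\Tr=\sum_{\sigma\in G}\sigma$ sends $\fg S_\infty$ into $A_\infty$. Moreover, for each $b\in\fg$ there are finitely many $s_i\in\fg S_\infty$ and $s_i'\in S_\infty$ such that
\begin{equation}\label{dual}
bz\equiv\sum_i\Tr(s_iz)s'_i \pmod p\qquad\text{for all }z\in S_\infty.
\end{equation}
Indeed, we may assume $b=b'b''$ with $b',b''\in\fg$. Theorem~\ref{purity}(2) gives elements with $\sum_i s_i'\sigma(s_i)\equiv b'\delta_{\sigma,1}$, and we multiply the $s_i$ by $b''$.

\begin{Definition}
An element $\eta\in I_\fp\otimes S/\pi$ is \textit{traceless} if $\Tr(s\eta)=0$ in $I_\fp\otimes A_\infty/\pi$ for all $s\in\fg S_\infty$.
\end{Definition}

\begin{Lemma}\label{traceless}
An element $\eta\in I_\fp\otimes S/\pi$ is traceless in each of the following cases:
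\begin{enumerate}
\item $\eta$ maps into $N_\fp$;
\item $\eta$ vanishes in $I_\fp\otimes B'/\pi$ for some perfectoid balanced big Cohen-Macaulay $A^+$-algebra $B'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The element $\tau=\Tr(s\eta)$ lies in some $I_\fp\otimes A_n/\pi$. Its image in $I_\fp\otimes A^+/\pi$ is an $A^+$-linear combination of the conjugates $\sigma(\eta)$. Extend each $\sigma\in G$ to an automorphism of $A^+$.

(1): All conjugates are $p$-almost zero, and hence so is $\tau$. By flatness, the annihilator of $\tau$ in $A^+$ is extended from $A_n$. The extension of a proper ideal of $A_n$ cannot contain every $p^\epsilon$, since a valuation centered at the maximal ideal has a positive lower bound on it. So $\tau=0$.

(2): Apply Theorem~\ref{dominate} to the twists of $B'$ by the $\sigma^{-1}$, and complete. We get a big Cohen-Macaulay $A^+$-algebra over which every $\sigma(\eta)$ vanishes. It is faithfully flat over $A_n$, so $\tau=0$.
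\end{proof}

By \eqref{dual}, a traceless element is killed over $A^+$ by all roots of $g$. To replace $g$ by $p$ we use root stacks.

\begin{Discussion}\label{stack}
Take $X\to\Spec S$ as in Lemma~\ref{alteration} and write $\operatorname{div}(g)=\sum a_iD_i$. We work on the v-site of affinoid perfectoid pairs $(C,C^+)$ over $(\fo[1/p],\fo)$. On such a pair, the cohomology of $\cO^+/\pi$ is $p$-almost isomorphic to $C^+/\pi$ (\cite{Sc}, Proposition 8.8).

Let $U=\Spec\Lambda$ be an affine open of $X$ on which each $D_i$ has an equation $t_i$. Let $Y_U$ be the v-sheaf of $\Z_p[\zeta]$-algebra maps $y:\Lambda\to C^+$. Let $\cY_U\to Y_U$ be the stack that classifies, for every $i$, a compatible system of $p^n$-th roots $(L_{i,n},s_{i,n})$ of the pullback of $(\cO(D_i),1)$. Here $L_{i,n}$ is an invertible $\cO^+$-module and $s_{i,n}$ is a section. Equivalently, one adjoins compatible $p$-power roots of each $t_i$ and divides by one copy of $\Z_p(1)$ for each $i$. Fix a finite cover of $X$ by such opens. We define $R\Gamma(\cY,-)$ as the \v Cech totalization of the complexes $R\Gamma(\cY_U,-)$.

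Consider a sequence of complexes $(K_j)$ of $\fo$-modules, uniformly bounded below. Call it \textit{negligible} if for each $m$ the module $H^m(K_j)$ is killed by an element of $\fo$ whose valuation tends to $0$ as $j\to\infty$. This property is stable under shifts and extensions.
\end{Discussion}

The next proof combines a tubular neighborhood in the manner of Kiehl with the Kummer computation of Faltings~\cite{Fa}.

\begin{Lemma}\label{tube}
Fix integers $b_i\ge0$. The cones of the maps
$$
R\Gamma(\cY,\cO^+/\pi)\to R\Gamma\Big(\cY,\big(\textstyle\bigotimes_iL_{i,j}^{b_i}\big)/\pi\Big),\qquad j\ge0,
$$
given by the sections $s_{i,j}$, form a negligible sequence.
\end{Lemma}

\begin{proof}
It suffices to treat one open $U=\Spec\Lambda$ and one divisor at a time. So put $t=t_1$ and $\beta=b_1/p^j$. We consider the cone $\mathcal C_j$ of $L'/\pi\to (L'\otimes_{\cO^+} L_{1,j}^{b_1})/\pi$, where $L'$ is a product of powers of the $L_{i,j}$ with $i\ne1$.

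We first find a $V[\zeta]$-linear derivation $\partial$ of $\Lambda$ and an integer $a\ge0$ with
$$
\partial t\equiv p^a\pmod t,\qquad \partial t_i\in t_i\Lambda\quad(i\ne1).
$$
Write $\Lambda=A[Z_1,\ldots,Z_m]/J$, and let $\fq$ be a maximal ideal of $A[Z][1/p]$ containing $J$ and $t$. Its residue field is finite over $V[1/p]$. The minimal polynomials of the images of the variables $y,Z$ have invertible Jacobian at $\fq$, so the partial derivatives form a basis of the dual of $\fq/\fq^2$. Generators of $J_\fq$ and the $t_i$ lying in $\fq$ can be taken as part of a regular system of parameters. Take the derivation dual to $t$ and clear denominators. This gives a $V$-linear derivation of $\Lambda$ that preserves $t_i\Lambda$ for $i\neq1$ and sends $t$ outside $\fq$; it necessarily kills $\zeta$. Thus $t$ and the values at $t$ of such derivations generate the unit ideal of $\Lambda[1/p]$, which yields $\partial$.

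Choose $\varpi\in\fo$ with compatible $p$-power roots and $\varpi\fo=p^{2a+2}\fo$. Where $|t|\ge|\varpi|$, the cohomology sheaves of $\mathcal C_j$ are killed by $\varpi^\beta$. By Mayer-Vietoris it remains to treat the open part $Y_1\subseteq Y_U$ where $|t|\le|\varpi|$.

The additive group $p^{a+2}C^+$ acts on $Y_1(C,C^+)$ by
$$
y\mapsto y_b=\sum_{n\ge0}\frac{b^n}{n!}\,y\circ\partial^n .
$$
For $b=p^{a+2}b'$ we have $y_b(t)=y(t)+p^{2a+2}\big(b'+pF(b')\big)$, where $F$ is a restricted power series over $C^+$. Hence $b\mapsto y_b(t)$ is a bijection onto $\varpi C^+$. It follows that $Y_1\simeq Y_0\times\mathbb B$, where $Y_0=\{t=0\}$ and $\mathbb B$ is the unit disc with coordinate $t'=t/\varpi$. For $i\ne1$, the series expresses $y_b(t_i)$ as $y(t_i)$ times a functorial unit. So over $Y_1$ the stack $\cY_U$ is the product of the root stack $\cY_0$ of the $t_i$, $i\ne1$, on $Y_0$ and the root stack of $t'$ on $\mathbb B$. The module $L'$ comes from $\cY_0$.

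By the Leray spectral sequence, it suffices to bound the cohomology uniformly over the points $(C,C^+)$ of $\cY_0$ at which $L'$ is trivial. There our map is $p$-almost the map on $R\Gamma(\Z_p(1),-)$ induced by
$$
\bigoplus_{\alpha\ge0}(C^+/\pi)\,t'^{\alpha}\xrightarrow{\ \varpi^\beta\ }\bigoplus_{\alpha\ge-\beta}(C^+/\pi)\,t'^\alpha,\qquad\alpha\in\Z[1/p].
$$
For $\alpha\geq0$, the kernel and cokernel are killed by $\varpi^\beta$. For $-\beta\le\alpha<0$, a generator of $\Z_p(1)$ acts by a $p$-power root of unity $\zeta'$ of order at least $1/\beta$. The cohomology of that summand is killed by $\zeta'-1$, whose valuation is at most $2\beta$ times that of $p$. Since $\beta\to0$, the lemma follows.
\end{proof}

\begin{Proposition}\label{criterion}
An element $\eta\in I_\fp\otimes S/\pi$ maps into $N_\fp$ if and only if it is traceless.
\end{Proposition}

\begin{proof}
One direction is Lemma~\ref{traceless}. Suppose that $\eta$ is traceless. By \eqref{dual}, $\fg$ kills the image of $\eta$ in $I_\fp\otimes S_\infty/\pi$. It also kills $\operatorname{Tor}_m^{\Ab}(I_\fp,S_\infty/\pi)$ for $m>0$, since \eqref{dual} factors multiplication by $b\in\fg$ through a free $\Ab$-module. Put
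$$
S'=(S_\infty[Z^{1/p^\infty}]/(Z-g))_\pfd .
$$
By Theorem~\ref{purity}, every $g^{1/p^j}$ kills the image of $\eta$ in $I_\fp\otimes S'/\pi$, as well as $\operatorname{Tor}_m^{\Ab}(I_\fp,S'/\pi)$ for $m>0$.

The group $\Delta=\Z_p(1)^{r+1}$ acts on $S'$ through the roots of $T_1,\ldots,T_r,g$. The action is continuous, by the universal property of $S'$ applied to the perfectoid ring of continuous maps $\Delta\to S'$. Fix $j$, let $\chi$ be the character by which $\Delta$ acts on $g^{1/p^j}$, and put
$$
K_n=R\Gamma\big(\Delta,(S'/\pi)(\chi^{-n})\big).
$$
Multiplication by $g^{1/p^j}$ gives maps $K_n\to K_{n+1}$, and $\eta$ defines a class in $H_\fp(K_0)$. The module $H_\fp(K_n)$ has a filtration whose successive quotients are subquotients of
$$
H^m\big(\Delta,\operatorname{Tor}_m^{\Ab}(I_\fp,S'/\pi)(\chi^{-n})\big),\qquad0\le m\le c.
$$
The first transition map kills the image of $\eta$ in the quotient with $m=0$. Every transition map is zero on the quotients with $m>0$. Hence $\eta$ vanishes in $H_\fp(K_{c+1})$.

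On $\cY_U$, the modules $L_n=\bigotimes_iL_{i,n}^{a_i}$ are compatible roots of $\cO(\operatorname{div}g)$. Compatible roots of the $T_i$, together with compatible bases of the $L_n$ starting from $g^{-1}$, form a $\Delta$-torsor over $\cY_U$. On this torsor the canonical sections of the $L_n$ give roots of $g$, so $S'$ maps equivariantly to the sections of $\cO^+$. By descent we get maps $K_n\to R\Gamma(\cY,L_j^n/\pi)$ compatible with the transitions. So $\eta$ vanishes in $H_\fp(R\Gamma(\cY,L_j^{c+1}/\pi))$ for every $j$. Since $I_\fp$ has finite flat dimension, Lemma~\ref{tube} shows that the image of $\eta$ in $H_\fp(R\Gamma(\cY,\cO^+/\pi))$ is killed by the maximal ideal of $\fo$.

Finally, the fractional ideals $t_i^{-1/p^n}\Lambda^+$ define a point of $\cY_U$ with values in $(\widehat{\Lambda^+}[1/p],\widehat{\Lambda^+})$, compatibly in $U$. Pulling back maps $R\Gamma(\cY,\cO^+/\pi)$ to a complex that is $p$-almost isomorphic to $R\Gamma(X^+,\cO/\pi)=A^+/\pi$ (Theorem~\ref{Bhatt}). These maps are compatible with the maps from $S/\pi$, so $\eta$ maps into $N_\fp$.
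\end{proof}

\begin{Corollary}\label{length}
Assume that $N_\fq=0$ for all primes $\fq\subsetneq\fp$, and let $Q\subseteq A^+/\pi$ be a finitely generated $\Ab$-submodule. Then the intersection of $N_\fp$ with the image of $I_\fp\otimes Q$ has finite length over $\Ab_\fp$.
\end{Corollary}

\begin{proof}
Choose $S$ containing lifts $z_1,\ldots,z_m$ of generators of $Q$. Let $Q^*$ be the quotient of $\Ab^m$ by all the vectors $(\lambda(\Tr(sz_i)))_i$, where $s\in\fg S_\infty$ and $\lambda\in\Hom_{\Ab}(A_\infty/\pi,\Ab)$. Let $z\in Q^*\otimes A^+/\pi$ be the image of $(z_1,\ldots,z_m)$. Since $A_\infty/\pi$ is free, an element $\sum a_i\otimes z_i\in I_\fq\otimes S/\pi$ is traceless exactly when $(a_i):\Ab^m\to I_\fq$ factors through $Q^*$. So Proposition~\ref{criterion} gives, for every prime $\fq$,
$$
N_\fq\cap\operatorname{Im}(I_\fq\otimes Q)=\{(a\otimes1)(z)\mid a\in\Hom(Q^*,I_\fq)\}.
$$
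Let $Q_0$ be the largest submodule of $Q^*_\fp$ of finite length. Then $Q^*_\fp/Q_0$ embeds in a finite sum of modules $I_\fq$ with $\fq\subsetneq\fp$. By the hypothesis and the flatness of $A^+/\pi$, the localization of $z$ lies in $Q_0\otimes A^+/\pi$. Hence the module in question is a quotient of $\Hom(Q_0,I_\fp)$.
\end{proof}

\section{Fontaine rings and Witt vectors on a regular alteration}

In this section $k$ is infinite. Put
$$
\widetilde P=A[[u]],\quad P=\Ab[[u]],\quad q=1+u,\quad\mu=q^{p^2}-1,\quad\Phi=(q^{p^3}-1)/\mu .
$$
Then $\widetilde P/\Phi=A[\zeta]$, and $\Phi\equiv u^e\pmod p$ with $e=p^3-p^2\ge4$.

Let $\bE=\bE(A^+)$. The chosen roots of the $T_i$ give compatible maps $\Ab^{1/p^n}\to A^+/p$. The rules $a\mapsto(a^{1/p^n})_n$ for $a\in\Ab$ and $q\mapsto(\zeta_3,\zeta_4,\ldots)$ make $\bE$ a $P$-algebra. The element $u$ is a nonzerodivisor on $\bE$, and $\bE/u=A^+/\pi$. Put $\cE=\bE[1/u]/\bE$.

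We identify $\Spec\Ab$ with $V(u)\subset\Spec P$ and use the notation $H_\fp$ also for complexes of $P$-modules supported there. Since $A^+/\pi$ is flat over $\Ab$, we have $H^i_\fp(\cE_\fp)=0$ for $i<c$. Hence $I_\fp\otimes A^+/\pi=H_\fp(u^{-1}\bE/\bE)$ is the kernel of $u$ on $H_\fp(\cE)$. Thus $N_\fp$ consists of the elements of $H_\fp(\cE)$ killed by all $u^{1/p^n}$. In particular, $\bF$ acts bijectively on $N_\fp$. The goal of this section is the following.

\begin{Proposition}\label{orbit}
For every $\eta\in N_\fp$ there is a finitely generated $P$-submodule $Q\subset\cE$ such that all $\bF^n(\eta)$, $n\geq0$, lie in the image of $H_\fp(Q)\to H_\fp(\cE)$.
\end{Proposition}

The proof uses a sheaf of algebras $\cD$ with operators $\theta$. Up to completion, $\cD$ is the reduction modulo $p$ of a prismatic envelope~\cite{BS}, and the $\theta$ are $q$-Higgs operators (compare~\cite{Ts}), one of which differentiates $q$ itself. We construct both directly.

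\begin{Discussion}\label{setup}
Let $S\subset A^+$ be finite over $A[\zeta]$, and let $X\to\Spec S$ be a projective regular alteration (Lemma~\ref{alteration}). Embed $X$ in $\mathbb P^N_{A[\zeta]}\subset\mathbb P^N_{\widetilde P}$. Let $\widetilde\cO$ be the structure sheaf of $\mathbb P^N_{\widetilde P}$, let $\cJ\subset\widetilde\cO$ be the ideal of $X$, and put $\cO=\widetilde\cO/p$ and $X_0=V(\pi)\subset X$. We restrict all sheaves to the topological space $V(p,u)$.

Stratify the reduced geometric closed fiber of $X$ by smooth subvarieties. As $k$ is infinite, Bertini's theorem gives homogeneous coordinates $Z_0,\ldots,Z_N$ such that every coordinate subspace meets every stratum transversally. Then at each closed point $x\in X$, the affine coordinates $Z_a/Z_b$ vanishing at $x$ are part of a regular system of parameters of $\cO_{X,x}$.

By formal \'etaleness there is a ring map $w:\widetilde\cO\to W(\cO)$ to the Witt vectors that lifts the projection, is $u$-adically continuous, and sends $q$, $T_i$ and $Z_a/Z_b$ to their Teichm\"uller representatives. For each of the variables $q,T_i,Z_a$ there is likewise an endomorphism $\gamma$ of $\widetilde\cO$ that multiplies this variable by $q^{p^3}$ and fixes the others. Uniqueness of liftings shows that $W(\gamma)\circ w=w\circ\gamma$ and that $\gamma\equiv\mathrm{id}$ modulo $\mu\Phi$. For each $\gamma$ put
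$$
\nabla=\frac{\gamma-1}{\mu\Phi}\ \text{ on }\widetilde\cO,\qquad
\theta=\frac{\gamma-1}{u^{p^2}}\ \text{ on }\cO[1/u].
$$
Modulo $(p,u^{p^3})$, the map $\nabla$ is the logarithmic derivation $\partial$ of the corresponding variable, such as $T_i\,\partial/\partial T_i$. In particular $\nabla\Phi\in(p,u^2)$, because $p$ divides $e$. We have
\begin{equation}\label{rules}
\theta(\cO)\subseteq u^e\cO,\qquad\theta(ab)=\gamma(a)\theta(b)+\theta(a)b,\qquad\theta\circ\bF=u^e\,\bF\circ\theta .
\end{equation}

For $f\in\cJ$, consider the vector $w(f)/w(\Phi)\in W(\cO[1/u])$ and give its $s$-th component the weight $p^s$. Let $\cD_j\subset\cO[1/u]$ be the $\cO$-module spanned by the products of such components of total weight at most $j$, and put $\cD=\bigcup_j\cD_j$. The Witt polynomials are isobaric, so the vectors whose $s$-th component lies in $\cD_{p^s}$ for all $s$ form a $W(\cO)$-module. For the same reason it suffices to let $f$ run through generators of $\cJ$. Thus each $\cD_j$ is coherent. Outside $X_0$ we have $\cD=\cO[1/u]$. Finally, let $\cV=\bigoplus_j\cV_j$ be the graded ring of $\cD/u$ for the filtration by the images of the $\cD_j$.
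\end{Discussion}

The regularity of $X$ enters through the next lemma.

\begin{Lemma}\label{envelope}
\mbox{}
\begin{enumerate}
\item Each $\cV_j$ is a vector bundle on $X_0$, with $\cV_0=\cO_{X_0}$, and
$\cD_j\cap u\cD\subseteq u\cD_j+u^2\cD_{j+1}$.
\item Each $\theta$ satisfies $\theta(\cD_j)\subseteq\cD_{j-1}+u^2\cD_j$.
\item The induced $\cO_{X_0}$-linear maps $\theta:\cV_j\to\cV_{j-1}$ commute with one another, and their transposes generate $\bigoplus_j\cV_j^\vee$ from $\cV_0^\vee$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We work in the stalks at a closed point $x\in X_0$. Modulo the square of the maximal ideal of $\widetilde\cO$ we have $\Phi\equiv p\not\equiv0$. As $X$ is regular, we can write $\cJ=(\Phi,f_1,\ldots,f_h)$, where the $f_i$ and the affine coordinates vanishing at $x$ map to part of a regular system of parameters of $\cO$. Their differentials are independent in $\Omega_{\cO/\mathbb F_p}\otimes_{\cO}\kappa(x)$. This space has as a basis the differentials of $q$, the $T_i$ and the affine coordinates. Therefore the matrix $(\partial f_i)$, indexed by $i$ and the logarithmic derivations $\partial$, has rank $h$ at $x$. Write
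$$
w(f_i)=(f_{i,s})_{s\geq0},\qquad \xi_i=w(f_i)/w(\Phi)=(x_{i,s})_{s\geq0}.
$$

(1): Let $C_n$ be the $\cO$-algebra with generators $x_{i,s}$ for $s\le n$, subject to the equality of the components $0,\ldots,n$ of $w(\Phi)\xi_i$ and $w(f_i)$. Then $C_n[1/u]=\cO[1/u]$. Since $w(\Phi)=p$ in $W(\cO/u)$, the relations modulo $u$ read
$$
f_{i,0}=0,\qquad x_{i,s}^p=f_{i,s+1}\quad(s<n).
$$
So $u$ followed by the relations is a regular sequence in a Noetherian polynomial ring. Permuting it locally shows that $u$ is a nonzerodivisor on $C_n$. Hence $\cD=\varinjlim C_n$, and $\cD/u$ is free over $\cO_{X_0}$ on the \textit{standard} monomials in the $x_{i,s}$, those with all exponents less than $p$.

The relations give $x_{i,s}^p\in f_{i,s+1}+u\cD_{p^{s+1}}$. So $\cD_j$ is the sum of $u\cD_j$ and the span of the standard monomials of weight at most $j$. It follows that
$$
\cV=\cO_{X_0}[x_{i,s}]/(x_{i,s}^p).
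$$
If a combination of standard monomials lies in $u\cD$, its coefficients lie in $(u,f_{1,0},\ldots,f_{h,0})$. Since $f_{i,0}=u^ex_{i,0}$, this proves (1).

(2): Fix $\gamma$ and $i$, and drop $i$ from the notation. From $\gamma(f)=f+\mu\Phi\nabla f$ and $\gamma(\Phi)=\Phi(1+\mu\nabla\Phi)$ we get
$$
W(\gamma)(\xi)=\xi+w(\mu)\nu,\qquad \nu=\frac{w(\nabla f)-\xi\,w(\nabla\Phi)}{w(1+\mu\nabla\Phi)} .
$$
The components of $\nu$ satisfy $\nu_s\in\cD_{p^s}$ and $\nu_0\in\nabla f+u^2\cD_1$. Also $w(\mu)=[1+t]-1$ with $t=u^{p^2}$.

Treat $x_s,\nu_s,t$ for a moment as indeterminates over $\Z$. The $s$-th component of $\xi+([1+t]-1)\nu$ has the form $x_s+t\ell_s+t^2\ell'_s$, where $\ell_s,\ell'_s$ are isobaric of weight $p^s$ in $(x,\nu)$ and $\ell_s$ does not involve $t$. The $s$-th ghost component of $[1+t]-1$ is $p^st$ modulo $t^2$. Comparing the coefficients of $t$ in the $s$-th ghost components and dividing by $p^s$ gives
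$$
\sum_{m=0}^sx_m^{p^{s-m}-1}\ell_m\equiv\nu_0^{p^s}\pmod p .
$$
Thus $\ell_s\equiv\sum_{m\le s}c_{s,m}\nu_0^{p^m}$, where $c_{s,m}$ is a polynomial in $x$ of weight $p^s-p^m$. Moreover $c_{0,0}=1$, and $c_{s,0}=-x_{s-1}^{p-1}c_{s-1,0}$ in $\cV$. Since $\theta(x_s)=\ell_s+u^{p^2}\ell_s'$, we obtain
\begin{equation}\label{symbol}
\theta(x_s)\in c_{s,0}\nabla f+\cD_{p^s-2}+u^2\cD_{p^s}.
\end{equation}
Now (2) follows from \eqref{rules}.

(3): Each $\theta$ induces an $\cO_{X_0}$-linear derivation of $\cD/u$, and hence a derivation of $\cV$ of degree $-1$. By \eqref{symbol} it equals $\sum_i(\partial f_i)\delta_i$, where $\delta_i$ is the derivation with
$$
\delta_i(x_{i,s})=(-1)^s(x_{i,0}\cdots x_{i,s-1})^{p-1},\qquad\delta_i(x_{i',s})=0\quad(i'\ne i).
$$
The $\delta_i$ commute. For fixed $i$ there is exactly one standard monomial in the $x_{i,s}$ of each weight $n$. For $n>0$, $\delta_i$ sends it to a unit times the one of weight $n-1$. So the transposes of the $\delta_i$ generate $\bigoplus\cV_j^\vee$ from $\cV_0^\vee$. Since $(\partial f_i)$ has rank $h$, every $\delta_i$ is an $\cO_{X_0}$-linear combination of the operators $\theta$.
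\end{proof}

Put $\cM=\cO[1/u]/\cD$. This sheaf is supported on $X_0$ and carries the operators $\bF$ and $\theta$. Let $\cM_j$ be the image of $\sum_{a=1}^ju^{-a}\cD_{j-a}$. These coherent subsheaves exhaust $\cM$, and $\cM_0=0$.

\begin{Lemma}\label{graded}
The operators $u$ and $\theta$ send $\cM_j$ into $\cM_{j-1}$, and they induce commuting $\cO_{X_0}$-linear operators of degree $-1$ on $\gr\cM$. Each $\gr_j\cM$ is a vector bundle on $X_0$, and $\bigoplus_j(\gr_j\cM)^\vee$ is a quotient of the polynomial algebra $\cO_{X_0}[u,\theta]$ on these operators.
\end{Lemma}

\begin{proof}
By Lemma~\ref{envelope}(1), multiplication by $u^{-a}$ on the $a$-th summand defines a surjection
$$
\bigoplus_{a=1}^j\cV_{j-a}\to\gr_j\cM .
$$
An element of the kernel is represented by sections $s_a\in\cD_{j-a}$ with $\sum u^{-a}s_a\in\cD$. For the largest index $a$ present, $s_a\in u\cD$, so its class is zero. By Lemma~\ref{envelope}(1), we may absorb $u^{-a}s_a$ into the terms of index $a-1$ and $a-2$, or into $\cD$, without changing their classes. By descending induction the map is injective.

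In this decomposition $u$ acts by lowering $a$. Since $\theta(u^{-a})\in u^{-a+3}\cO$, Lemma~\ref{envelope}(2) shows that $\theta$ lowers the filtration and acts on each summand by $\cV_{j-a}\to\cV_{j-a-1}$. We conclude by Lemma~\ref{envelope}(3).
\end{proof}

\begin{Lemma}\label{compare}
There is a map $\psi:R\Gamma(\cM)\to\cE$ in the derived category of $P$-modules such that $H_\fp(\psi)$ commutes with $\bF$. Its composite with $S/\pi\to R\Gamma(\cO_{X_0})=R\Gamma(\cM_1)\to R\Gamma(\cM)$ is the natural map $S/\pi\to A^+/\pi\simeq u^{-1}\bE/\bE\subset\cE$.
\end{Lemma}

\begin{proof}
Embed the function field of $X$ in the fraction field of $A^+$ over $S$, and choose compatible $p$-power roots of the nonzero functions $Z_a/Z_0$. Let $U$ be an intersection of standard charts, and put $\Lambda=\Gamma(U\cap X,\cO_X)$ and $\bE_U=\bE(\Lambda^+)$. The chosen roots extend $P\to\bE$ to maps $\cO(U)\to\bE_U$, compatibly in $U$.

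Fontaine's map $W(\bE_U)\to\widehat{\Lambda^+}$ has kernel generated by the image of $w(\Phi)$ (\cite{BMS}, Lemma 3.10 and Example 3.16). The composite
$$
\widetilde\cO(U)\xrightarrow{\,w\,}W(\cO(U))\to W(\bE_U)\to\widehat{\Lambda^+}
$$
is the natural map, because the two agree modulo $p$ and on $q$, $T_i$ and $Z_a/Z_b$. Hence for $f\in\cJ(U)$ the vector $w(f)/w(\Phi)$ maps into $W(\bE_U)$. So $\cD(U)$ maps into $\bE_U$, and we obtain maps $\cM(U)\to\bE_U[1/u]/\bE_U$ commuting with $\bF$.

The natural map from $\cE$ to the \v Cech complex of the modules $\bE_U[1/u]/\bE_U$ is a quasi-isomorphism. Indeed, filtering by powers of $u$ reduces this to the equality $R\Gamma(X^+,\cO/\pi)=A^+/\pi$, which follows from Theorem~\ref{Bhatt}(2). This gives $\psi$ with the stated properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{orbit}]
Choose $S$ such that $\eta$ comes from $H_\fp(S/\pi)$, and put $M=H_\fp(R\Gamma(\cM))$. This is the cohomology of $\cM$ on $X_0\otimes\Ab_\fp$ with supports in the closed fiber. So the additive sheaf maps $\bF$ and $\theta$ act on $M$, and the last two rules of \eqref{rules} hold there, with $a\in P_\fp$. Let $M_j\subseteq M$ be the image of $H_\fp(R\Gamma(\cM_j))$. Then $M=\bigcup M_j$.

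By Lemma~\ref{compare}, $\eta=\psi(\widetilde\eta)$ for some $\widetilde\eta\in M_1$. Every $\theta$ kills $\cM_1$, so it kills $\widetilde\eta$, and by \eqref{rules} it kills all $\bF^n(\widetilde\eta)$. Put
$$
\widetilde L=\sum_{n\ge0}P_\fp\,\bF^n(\widetilde\eta)\subseteq M .
$$
Then $\theta(\widetilde L)\subseteq u\widetilde L$, because $\theta(P_\fp)\subseteq uP_\fp$. Give $\widetilde L/u\widetilde L$ the filtration induced by the $M_j$. Its associated graded module is killed by $u$ and by all $\theta$. Compatibly with these operators, it is a graded subquotient of $\gr M$, and hence of
$$
\bigoplus_jH_\fp(R\Gamma(\gr_j\cM)).
$$

Let $\omega$ be the dualizing complex of $X_0$ relative to $\Ab$. By local duality and Grothendieck duality, the degreewise Matlis dual of the last module is
$$
\Big(\bigoplus_jH^0\big(X_0,(\gr_j\cM)^\vee\otimes_{\cO_{X_0}}\omega\big)\Big)\otimes\widehat{\Ab_\fp}.
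$$
By Lemma~\ref{graded} and the finiteness theorem for the proper map $X_0\to\Spec\Ab$, this is a finitely generated graded module over the polynomial ring $\widehat{\Ab_\fp}[u,\theta]$. A graded subquotient killed by all the variables therefore lives in finitely many degrees. Consequently
$$
\widetilde L=(\widetilde L\cap M_j)+u\widetilde L\qquad\text{for some }j .
$$

Since $\psi(\widetilde L)\subseteq N_\fp$, we have $\psi(u\widetilde L)=0$. So every $\bF^n(\eta)$ lies in $\psi(M_j)$. Finally, $R\Gamma(\cM_j)$ is a perfect complex over the regular ring $P$. Its map to the module $\cE$ therefore factors through a finitely generated submodule $Q$.
\end{proof}

\section{Statement and proof of the main theorems}

\begin{Theorem}\label{vanish}
If $k$ is infinite, then $N_\fp=0$ for every prime $\fp$ of $\Ab$. If $k$ is finite, then $N_\fp=0$ for the maximal ideal $\fp$.
\end{Theorem}

\begin{proof}
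Let $k$ be infinite. By induction on the height, assume $N_\fq=0$ for $\fq\subsetneq\fp$. Let $\eta\in N_\fp$ and $L=\sum_{n\geq0}P_\fp\bF^n(\eta)\subseteq N_\fp$. Take $Q$ as in Proposition~\ref{orbit}, and choose $s$ with $u^{p^s}Q=0$. The module $Q'=\bF^{-s}(Q)$ lies in $u^{-1}\bE/\bE\simeq A^+/\pi$. It is finitely generated over $P^{1/p^s}$, hence over $P$, hence over $\Ab$. Since $L\subseteq\bF^{-s}(L)$, the module $L$ lies in the image of $I_\fp\otimes Q'$. By Corollary~\ref{length}, $L$ has finite length.

So a fixed power of $\fp P_\fp$ kills $\bF^n(L)$ for all $n$. As $\bF$ is bijective on $H_\fp(\cE)$, it follows that $L$ is killed by all $p$-power roots in $\bE$ of elements of $\fp\subset P$.

The support of the $\bE_\fp$-module $H_\fp(\cE)$ consists of primes $\mathfrak P$ of $A^+/\pi$ lying over $\fp$. It suffices to show that $L$ vanishes at each such $\mathfrak P$. Put $D=A^+_{\mathfrak P}$. The ring $\bE(D)$ is local, with algebraically closed residue field $\kappa$. Its maximal ideal $\fn$ is generated by the $p$-power roots of elements of $\fp$. Since $\bE(D)/u^a=(\bE/u^a)_{\mathfrak P}$ for all $a$, we have
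$$
H_\fp(\cE)_{\mathfrak P}=H^{c+1}_\fn(\bE(D)).
$$
The image of $L$ in this module spans a finite-dimensional $\kappa$-vector space on which $\bF$ acts injectively. Such a space is spanned by vectors fixed by $\bF$. By the Artin-Schreier sequence, the fixed vectors come from the \'etale cohomology group
$$
H^{c+1}_{\fn}(\bE(D),\mathbb F_p)\simeq H^{c+1}_{\mathfrak P}(D,\mathbb F_p),
$$
where the isomorphism is Theorem~\ref{tilt}. Now $\Spec D$ and its punctured spectrum are irreducible, and all their local rings are strictly henselian. So the \'etale cohomology of $\mathbb F_p$ on either scheme equals the Zariski cohomology, which is $\mathbb F_p$ in degree $0$. The displayed group is therefore zero, and $L=0$.

If $k$ is finite, let $A'=W(\overline k)[[y_2,\ldots,y_d]]$. The map $A\to A'$ is regular. Applying Lemma~\ref{descent} to the finite normal extensions of $A$ shows that
$$
A^+/(\pi,y_2^n,\ldots,y_d^n)\to A'^+/(\pi,y_2^n,\ldots,y_d^n)
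$$
is injective for all $n$. Passing to the direct limit reduces us to the first case.
\end{proof}

\begin{Theorem}\label{inject}
Let $(R,\fm)$ be a complete local domain of mixed characteristic and dimension $d$, with $F$-finite residue field. Then $H^d_\fm(R^+)\to H^d_\fm(B')$ is injective for every perfectoid big Cohen-Macaulay $R^+$-algebra $B'$.
\end{Theorem}

\begin{proof}
After completing $B'$, we may assume that it is balanced. By Cohen's structure theorem we may assume $R=A$. If the kernel is nonzero, it contains a nonzero element killed by $\pi$. Let $\fp$ be the maximal ideal of $\Ab$. As $\widehat{A^+}$ and $B'$ are big Cohen-Macaulay, the map on $\pi$-torsion is $I_\fp\otimes A^+/\pi\to I_\fp\otimes B'/\pi$. An element of its kernel comes from $I_\fp\otimes S/\pi$ for some $S$ as in Section 3. By Lemma~\ref{traceless}(2) and Proposition~\ref{criterion} it lies in $N_\fp$, so it is zero by Theorem~\ref{vanish}.
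\end{proof}

We can now prove the Main Theorem. Write $R$ as a finite extension of $V[[y]]$, where $V$ is a Cohen ring. If the residue field is not $F$-finite, let $V\to V'$ be a map of Cohen rings lifting its inclusion in its perfect closure. Embed $R^+$ in $V'[[y]]^+$, and let $R'$ be the subring generated by $R$ and $V'[[y]]$. This is a complete local domain with perfect residue field, in which systems of parameters of $R$ remain systems of parameters.

\begin{Theorem}\label{final}
Statements $(1)$, $(2)$ and $(3)$ of the Main Theorem hold for $B=\widehat{R'^+}$.
\end{Theorem}

\begin{proof}
Statement (1) is Theorem~\ref{Bhatt} for $R'$. It implies that $B/\ux B$ embeds in $H^d_\fm(B)=H^d_\fm(R'^+)$. So (3) follows from Theorem~\ref{inject} for $R'$.

For (2) we use a construction due to Gabber. Let $\eta\in B/\ux B$ be killed by elements $b_n\in R^+$ with $v(b_n)\to0$. Put $b=(b_n)\in\prod_nB$ and $C=(\prod_nB)[1/b]$. We claim that $\ux C\ne C$. Otherwise there is $m$ with $b_n^m\in\ux B$ for all $n$. Over a complete local domain, the contraction of an ideal extended to a big Cohen-Macaulay algebra lies in its integral closure (\cite{Ho}, Corollary 2.4 and Theorem 5.10). Applied to $R[b_n]$, this gives $m\,v(b_n)\ge\min_iv(x_i)>0$ for all $n$, a contradiction.

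Hence $\ux$ is a regular sequence on $C$, and the $\fm$-adic completion $B'$ of $C$ is big Cohen-Macaulay. It is perfectoid, since products and completed localizations of perfectoid rings are perfectoid (\cite{CS}, 2.1.6 and 2.1.11). Under the diagonal map, $\eta$ goes to an element of $B'/\ux B'$ killed by the unit $b$. By (3), $\eta=0$.
\end{proof}

\section{Concluding remarks}

We close with three consequences. For an $\fm$-primary ideal $I$, Heitmann's extended plus closure $I^{\mathrm{epf}}$ consists of the $z\in R$ for which some $0\ne b\in R$ satisfies $b^{1/n}z\in IR^+$ for all $n$. The Main Theorem gives the following at once.

\begin{Corollary}
Let $R$ be as in Theorem~\ref{inject}, and let $I$ be generated by a system of parameters. Then
$$
IR^+\cap R=I^{\mathrm{epf}}=IB'\cap R
$$
for every perfectoid big Cohen-Macaulay $R^+$-algebra $B'$.
\end{Corollary}

Recall that $R$ is a \textit{splinter} if $R\to R^+$ is pure.

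\begin{Corollary}
Let $R$ be as in Theorem~\ref{inject}, and assume that $R$ is a normal $\mathbb Q$-Gorenstein splinter. Then $R\to B'$ is pure for every perfectoid big Cohen-Macaulay $R^+$-algebra $B'$. That is, $R$ is perfectoid BCM-regular in the sense of~\cite{MS}.
\end{Corollary}

\begin{proof}
Choose a canonical ideal $\omega$ with $\omega^{(n)}=fR$. The map $\omega\otimes_RR^+\to f^{1/n}R^+$ is an isomorphism at the primes of $R$ of height at most one. So the injective hull $E=H^d_\fm(\omega)$ of the residue field satisfies $E\otimes_RR^+\simeq H^d_\fm(R^+)$ as an $R^+$-module. By Theorem~\ref{inject}, $E\otimes_RR^+\to E\otimes_RB'$ is injective. Since $R$ is a splinter, $E\to E\otimes_RB'$ is then injective, which is equivalent to purity.
\end{proof}

The last corollary answers the motivating question of \cite{BMP}, Section 1.2, for the rings in its statement.

\begin{Corollary}
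Let $R$ be a normal Gorenstein domain, flat and of finite type over a complete discrete valuation ring of mixed characteristic with $F$-finite residue field. For an alteration $Y\to\Spec R$, let $\tau_Y$ be the image of the trace map $H^0(Y,\omega_{Y/R})\to R$. Then $\bigcap_Y\tau_Y=\tau_{Y_0}$ for a single alteration $Y_0$. In particular, this intersection commutes with localization.
\end{Corollary}

\begin{proof}
By \cite{BMP}, Theorem B (a) and (j), there is an ideal $\tau\subseteq R$ with two properties. First, $\tau[1/p]$ is the multiplier ideal of $R[1/p]$, which equals $\tau_Y[1/p]$ for all large $Y$ (\cite{BMP}, Section 1.2). Second, for a prime $\fp\ni p$ of height $c$, the ideal $\tau\widehat{R_\fp}$ is the annihilator of the kernel of $H^c_\fp(R_\fp)\to H^c_\fp(B')$, where $B'$ is a sufficiently large perfectoid big Cohen-Macaulay $(\widehat{R_\fp})^+$-algebra. Here $\widehat{R_\fp}$ is the $\fp$-adic completion.

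By Theorem~\ref{inject} and Lemma~\ref{descent}, this is the kernel of the map to $H^c_\fp(R^+_\fp)$. By Theorem~\ref{Bhatt}(2), it is the union of the kernels of the maps to $H^c_\fp(R\Gamma(Y,\cO_Y)_\fp)$. Matlis duality gives
$$
\tau\widehat{R_\fp}=\bigcap_Y\tau_Y\widehat{R_\fp}.
$$
Thus $\tau\subseteq\tau_Y$ for all $Y$. The ideals $\tau_Y$ form a decreasing directed family, so we may choose $Y_0$ for which $\tau_{Y_0}/\tau$ has the smallest support. This support lies in $V(p)$. Suppose that it has a generic point $\fp$. Then $(\tau_{Y_0}/\tau)_\fp$ has finite length, so the modules $(\tau_Y/\tau)_\fp$ stabilize. By the displayed equality they stabilize at zero, contrary to the choice of $Y_0$. Hence $\tau_{Y_0}=\tau$.
\end{proof}

Our argument leaves two questions open. The first is whether the Main Theorem holds for $\widehat{R^+}$ itself when the residue field is not $F$-finite. The second is whether Theorem~\ref{inject} holds for big Cohen-Macaulay $R^+$-algebras that are not perfectoid; that hypothesis on $B'$ was used only through Theorem~\ref{dominate}.

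\end{document}
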